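# A unitary modular functor for complex quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simply connected simple complex Lie group $G$ and every $0<q<1$, we construct Hilbert spaces for Chern–Simons theory with gauge group $G$ on all surfaces of negative Euler characteristic, including closed ones. They carry unitary actions of mapping class groups and factorize along curves as Plancherel integrals over the principal series of the quantum group $G_q$. We decompose the tensor product of any two principal series representations of $G_q$, answering a question of Buffenoir and Roche. We also prove that the $q$-Yang–Mills trace on skein algebras converges and is nonnegative for every $G$.

## 1. Introduction

Let $K\subset G$ be a maximal compact subgroup, with maximal torus $T$, Weyl group $W$, weight lattice $P$ and root lattice $Q$. The complex quantum group $G_q$ is the Drinfeld double of $K_q$. Its unitary principal series $\pi_{\mu,t}$ is indexed by $\Lambda=(P\times T)/W$. The Plancherel measure on $\Lambda$ is the image of

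$$dm=\frac1{|W|}\prod_{\alpha>0}\big(q^{(\alpha,\mu)}+q^{-(\alpha,\mu)}-t^\alpha-t^{-\alpha}\big)\,dt .$$

A main motivation for studying these representations is to quantize Chern–Simons theory with complex gauge group [W]. One expects a modular functor in which $(\Lambda,m)$ replaces the finite label set of the compact theory.

### Previous results

- Buffenoir and Roche [BR] decomposed tensor products of principal series for $G=SL_2$. They asked for the generalization to other $G$, whose classical case is treated in [Wi].
- Voigt and Yuncken [VY] proved the Plancherel formula for all $G$.
- For $SL_2$, Buffenoir, Noui and Roche [BNR] constructed unitary representations of the observables on punctured surfaces. Han [Han] treats holed spheres at other levels.
- Costantino and Martelli [CM] constructed unitary mapping class group representations at real $q$, for $SL_2$ and surfaces with at least one puncture.
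- Convergence of the Yang–Mills trace on closed surfaces is known for $SL_2$ [BFK] and $SL_3$ [FZ].
- Gaiotto and Teschner [GT] proposed a quantization based on a conjectural positive trace on the skein algebra. They predicted its compatibility with mapping class groups and factorization.

To our knowledge, the tensor product decomposition was open in every rank at least two, and no unitary modular functor with labels in $\Lambda$ had been constructed for any $G$.

### New results

A *labelled surface* is a compact oriented surface whose components have $\chi<0$, with parametrized boundary circles, each labelled by an element of $\Lambda$. We write a label as $\pi$ if the parametrization agrees with the boundary orientation, and as $\bar\pi$ otherwise.

**Theorem A (modular functor).** Every labelled surface has a Hilbert space $\mathcal H(\Sigma;\boldsymbol\pi)$, with the following properties.

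1. Isotopy classes of diffeomorphisms of labelled surfaces act functorially by unitaries. Disjoint union gives tensor product, and orientation reversal gives complex conjugation.
2. Cut $\Sigma$ along a family $\Gamma$ of $k$ disjoint parametrized curves, and suppose every component of the result $\Sigma_\Gamma$ has $\chi<0$. There is a canonical unitary
$$\Phi_\Gamma:\mathcal H(\Sigma;\boldsymbol\pi)\to\int_{\Lambda^k}^\oplus\mathcal H(\Sigma_\Gamma;\boldsymbol\pi,\boldsymbol\sigma,\bar{\boldsymbol\sigma})\,dm(\boldsymbol\sigma).$$
These unitaries are compatible with diffeomorphisms and with cutting in stages.
3. For all $\pi_1,\pi_2\in\Lambda$, the pair of pants $\Sigma_{0,3}$ gives
$$\pi_1\otimes\pi_2\cong\int_\Lambda^\oplus\mathcal H(\Sigma_{0,3};\pi_1,\pi_2,\bar\sigma)\otimes\sigma\,dm(\sigma).$$

In particular, the operators $\Phi_{\Gamma'}\Phi_\Gamma^{-1}$ for the four-holed sphere are unitary Racah operators for the principal series of every $G_q$. They satisfy the pentagon identity, because they are changes of coordinates on the single Hilbert space of the five-holed sphere.

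**Theorem B (fusion rules).** For all $(\mu_1,t_1)$ and $(\mu_2,t_2)$,

$$\pi_{\mu_1,t_1}\otimes\pi_{\mu_2,t_2}\cong M\cdot\int^\oplus_{\{[\mu,t]\in\Lambda\,:\ \mu\in\mu_1+\mu_2+Q\}}\pi_{\mu,t}\,dm,$$

where $M=1$ if $G=SL_2$ and $M=\infty$ otherwise.

Now let $\Sigma$ be connected with $\chi<0$. Its skein algebra $A(\Sigma)$ has an antilinear automorphism $z\mapsto z^\dagger$ that reverses Wilson loops (Section 7). If $\Sigma$ has $n\ge1$ boundary circles, let $\mathrm{YM}_0(z)$ be the coefficient of the empty graph in the spin network expansion of $z$. Write $L_a$ for a boundary loop coloured by the irreducible representation $a$, and $\chi_a$ for the ordinary character. For $\mathbf t\in T^n$ put

$$\mathrm{YM}(z)=\sum_{a_1,\dots,a_n}\mathrm{YM}_0(L^{(1)}_{a_1}\cdots L^{(n)}_{a_n}z)\prod_i\overline{\chi_{a_i}(t_i)}.$$

If $\Sigma$ is closed, remove a disc and put $\mathrm{YM}(z)=\sum_a d_a\,\mathrm{YM}_0(L_az)$, where $d_a$ is the quantum dimension.

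**Theorem C (observables and positivity).**

1. $A(\Sigma)$ acts on the left and right on a dense subspace of $\mathcal H(\Sigma;\boldsymbol\pi)$, with $(x,zy)=(xz^\dagger,y)$. The map $\Phi_\Gamma$ diagonalizes the Wilson loops along $\Gamma$.
2. The series $\mathrm{YM}$ converges absolutely and defines a trace with $\mathrm{YM}(z^\dagger z)\ge0$. If $n\ge1$ and $z\ne0$, the inequality is strict for almost every $\mathbf t$.
3. If $G=SL_2$ and $\Sigma$ is closed, the inequality is strict for all $z\ne0$. In genus at least 3, the mapping class group acts faithfully on $\mathcal H(\Sigma)$.

The Schur correlators of class $\mathcal S$ theories are expected to equal $\mathrm{YM}$ up to normalization [GRRY, GT]. With that identification, part 2 gives the non-strict form of the Gaiotto–Teschner positivity conjecture for closed surfaces and surfaces with full punctures. We do not prove strictness for closed surfaces in higher rank, give closed formulas for the Racah operators, or compare with geometric quantization.

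The construction combines string nets [Ki, Wa] with Rieffel's method of C\*-valued inner products. Convergence comes from a sharp estimate governed by the Euler characteristic (Proposition 4). Theorem B uses wave operators, in the spirit of the scattering theory of [SV].

## 2. The quantum group

We follow the conventions of [VY]. Inner products are antilinear in the first variable.

Let $\mathcal O$ be the Hopf $*$-algebra of $K_q$, with Haar state $h$ and inner product $h(\xi^*\eta)$. Let $\mathcal C$ be the category of finite-dimensional unitary left $\mathcal O$-comodules, with its positive spherical trace $\operatorname{Tr}$. Simple objects $a$ are indexed by dominant weights. The ordinary dimension $\dim a$ grows polynomially, while $d_a\ge q^{-(2\rho,a)}$. Hence

$$\sum_a(\dim a)^k d_a^{-\varepsilon}<\infty\qquad(k\geq 0,\ \varepsilon>0).\tag{1}$$

Let $(u_{ij})$ be the unitary matrix of coefficients of an irreducible representation $a$, in a weight basis with weights $\epsilon_i$. Then

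$$h(u_{ij}u_{kl}^*)=\delta_{ik}\delta_{jl}\,q^{-(2\rho,\epsilon_j)}/d_a,\qquad h(fu_{ij})=q^{(2\rho,\epsilon_i+\epsilon_j)}h(u_{ij}f).\tag{2}$$

Left and right multiplication by any element of $\mathcal O$ are bounded on $L^2(\mathcal O,h)$.

A unitary representation of $G_q$ is the completion of a unitary comodule $H$, with coaction $v\mapsto v_{(-1)}\otimes v_{(0)}$, together with a $*$-action of $\mathcal O$ for which the coaction satisfies

$$u_{ij}v\longmapsto\sum_{k,l}u_{ik}v_{(-1)}u_{jl}^*\otimes u_{kl}v_{(0)}.\tag{3}$$

Equivalently, $c_a(x\otimes v)=x_{(-1)}v\otimes x_{(0)}$ is a unitary half-braiding $a\otimes H\to H\otimes a$. In a suitable orthonormal basis, its matrix is the adjoint of the matrix $(u_{ij})$ of $\bar a$, acting on $H$. The half-braiding of a tensor product is the composite of those of the factors.

Let $\mathcal O_\mu$ be the span of all $u_{ij}$ with $\epsilon_j=\mu$. The representation $\pi_{\mu,t}$ is the comodule $\mathcal O_\mu$ with the action

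$$u_{ij}\cdot\xi=\sum_k t^{\epsilon_k}q^{(2\rho,\epsilon_k)}\,u_{ik}\,\xi\,u_{jk}^*.\tag{4}$$

For $X\in\mathcal C$ put $H(X)=\operatorname{Hom}_{K_q}(X,H)$, with inner product $\operatorname{Tr}(w^*v)$. The space $\pi_{\mu,t}(X)$ does not depend on $t$. Its dimension is the multiplicity of the weight $\mu$ in $X$.

## 3. String nets

### Inner products

In this section $\chi(\Sigma)$ is arbitrary. Let $S(\Sigma)$ be the span of $\mathcal C$-coloured graphs on $\Sigma$, modulo the relations that hold in embedded discs [Ki, Wa]. Graphs may end on the boundary. Their *boundary value* on each parametrized circle is an object of $\mathcal C$.

Cutting along a properly embedded arc identifies $S(\Sigma)$ with the direct sum, over simple $a$, of the spaces of the cut surface with extra boundary points $a,\bar a$. To obtain this decomposition, resolve the identity of the strands crossing the arc into simple summands. Naturality shows that the result is unchanged when a coupon crosses the arc. Gluing is the inverse map.

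Suppose every component of $\Sigma$ has boundary, and cut $\Sigma$ into discs along arcs $e$. Give each disc space $\mathcal C(1,A)$ the inner product $x^*y$. Declare different colourings $(a_e)$ orthogonal, and weight each by $\prod_e d_{a_e}^{-1}$. This defines a positive definite inner product $\langle\,,\rangle_\Sigma$.

It does not depend on the arcs. Adding an arc does not change it, because the composition map

$$\bigoplus_a\mathcal C(1,A\otimes a)\otimes\mathcal C(1,\bar a\otimes B)\to\mathcal C(1,A\otimes B)$$

is unitary for the weights $d_a^{-1}$. Any two such arc systems are related by isotopy and by adding and deleting arcs [Hat]. In particular, diffeomorphisms act unitarily.

### The tube category

Nets on the annulus form the *tube category* $\mathcal T$, with

$$\mathcal T(X,Y)=\bigoplus_a\mathcal C(Y\otimes a,a\otimes X).$$

We call $a$ the *degree*, and write composition as $\mathcal T(X,Y)\times\mathcal T(Y,Z)\to\mathcal T(X,Z)$. The involution $f\mapsto f^*$ reflects the annulus and takes adjoints of coupons. Attaching collars gives an action of $\mathcal T$ on $S(\Sigma)$ at each boundary circle. It is a left action if the parametrization agrees with the boundary orientation, and a right action otherwise.

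These are $*$-actions. Indeed, every annular diagram is a composite of isotopies of boundary points and of diagrams that are radial outside a small rectangle. The former act unitarily. For the latter, choose arcs that miss the rectangle; the claim then reduces to the definition of adjoints in $\mathcal C$.

It follows that $\tau(f)=\langle1,f\rangle$ is a trace and that $\langle f,g\rangle=\tau(f^*g)$. Fix orthonormal bases $\mathcal B(X,Y)$ of $\mathcal T(X,Y)$ consisting of homogeneous elements. An element $f\in\mathcal B(X,Y)$ of degree $a$, viewed as a morphism in $\mathcal C$, has $\operatorname{Tr}(f^*f)=d_a$.

**Lemma 1.** Suppose every component of $\Sigma$ has boundary. Let $x,y$ be nets crossing a simple closed curve $\gamma$ transversally, with values $X,Y$. Then

$$\langle x,y\rangle_\Sigma=\sum_{f\in\mathcal B(X,Y)}\langle x,fyf^*\rangle_{\Sigma_\gamma},$$

where $f$ and $f^*$ act at the two copies of $\gamma$. The sum is finite.

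*Proof.* Join one copy of $\gamma$ to $\partial\Sigma$ by a path. A regular neighbourhood of this copy together with the path is an annulus, cut off by an arc $\beta$. Cutting along $\beta$ commutes with the actions at $\gamma$ and introduces the same weights on both sides of the formula.

We may therefore assume $x=x_1x_2$ and $y=y_1y_2$, with $x_1,y_1$ in an annulus. Up to exchanging left and right, the sum is

$$\sum_f\tau(x_1^*y_1f^*)\langle x_2,fy_2\rangle=\langle x_2,x_1^*y_1y_2\rangle=\langle x,y\rangle.\qquad\square$$

### The Plancherel theorem

A representation $H$ of $G_q$ is a right $\mathcal T$-module. For $v\in H(X)$, $w\in H(Y)$ and $f$ of degree $a$, the action is given by

$$\langle w,vf\rangle=\operatorname{Tr}\big((w^*\otimes1)\,c_a\,(1\otimes v)\,f\big).\tag{5}$$

This identifies unitary representations of $G_q$ with Hilbert space modules over $\mathcal T$. The tube algebra is a full corner of the Drinfeld double [NY, PSV].

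Let $\mathcal T_r$ be the completion of $\mathcal T$ in the norm $\|f\|_r=\sup_{\pi\in\Lambda}\|\pi(f)\|$. In this corner, the results of [VY, §§3, 5, 7] read as follows.

- **(P1)** Every $\pi_{\mu,t}$ is irreducible. Two are equivalent exactly when their parameters are $W$-conjugate.
- **(P2)** We have $\tau(f)=\int\operatorname{tr}\pi(f)\,dm(\pi)$. The map $f\mapsto(\pi(f))_\pi$ is an isometry of $\mathcal T(X,Y)$ onto a dense subspace of $\int^\oplus\operatorname{Hom}(\pi(X),\pi(Y))\,dm$.
- **(P3)** The indicator function of each component of $\Lambda$ defines a central projection in $\mathcal T_r(X,X)$.

The formula in [VY] uses traces twisted by $K_{2\rho}$. For simple $X$, the twisted trace of $f$ on $\pi(X)\otimes X$ is $d_X\operatorname{tr}\pi(f)$, and its dual Haar weight is $d_X\tau(f)$. This gives the form stated in (P2).

**Lemma 2.** Let $A_j(\sigma):\operatorname{Hom}(\sigma(X_j),\sigma(Y_j))\to\mathcal K_\sigma$ be countably many bounded measurable fields of linear maps. Suppose their ranges span a dense subspace of each $\mathcal K_\sigma$. Then the sections $A_j(\sigma)\sigma(g)$, for $g\in\mathcal T(X_j,Y_j)$, span a dense subspace of $\int^\oplus\mathcal K_\sigma\,dm$.

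*Proof.* If $\Psi$ is orthogonal to these sections, then $A_j^*\Psi=0$ almost everywhere by (P2). Hence $\Psi=0$. $\square$

The same statements hold for tensor powers of $\mathcal T$.

## 4. The estimates

In this section, constants $C$ may depend on the fixed objects, nets and vectors, but never on the degrees.

**Lemma 3.** Fix $X,Y\in\mathcal C$. For simple $a,b$, the space $\mathcal C(Y\otimes a,b\otimes X)$ has dimension at most $C$. Given either of $a,b$, it is nonzero for at most $C$ values of the other, and then $C^{-1}\le d_a/d_b\le C$. Its elements satisfy

$$\|\phi\|^2\le C\,d_a^{-1}\operatorname{Tr}(\phi^*\phi).$$

*Proof.* If $c\subset Y\otimes a$ is simple, then $a\subset\bar Y\otimes c$. So $d_a/d_Y\le d_c\le d_Yd_a$, and $Y\otimes a$ has at most $d_Y^2$ simple summands. The same reasoning applies to $b\otimes X$, $c\otimes\bar X$ and $\bar Y\otimes c$. This proves the first assertions. Finally, $\operatorname{Tr}(\phi^*\phi)\ge(\min_c d_c)\|\phi\|^2$. $\square$

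**Proposition 4.** Let $\Sigma$ be connected with $n\ge1$ boundary circles, and fix $x,y\in S(\Sigma)$. Let $f_1,\dots,f_n$ be homogeneous unit vectors in $\mathcal T$, of degrees $a_1,\dots,a_n$, acting at the respective circles. Then

$$|\langle x,f_1\cdots f_n\,y\rangle_\Sigma|\le C\,d_{a_1}^{\chi(\Sigma)}.\tag{6}$$

Among the nonzero coefficients, any one degree determines the others up to $C$ choices, and all ratios $d_{a_i}/d_{a_j}$ are at most $C$.

*Proof.* Orient the strands $a_i$ along the boundary, replacing $a_i$ by $\bar a_i$ where necessary. Cut $\Sigma$ into one disc along $1-\chi(\Sigma)$ arcs. By linearity, assume that $x$ and $y$ each consist of one coupon in the disc, and cross each arc $e$ in simple strands $x_e$ and $y_e$.

The net $f_1\cdots f_ny$ crosses $e$ in an object $a_i\otimes y_e\otimes\bar a_j$. Only its $x_e$-isotypic part contributes to the inner product. The projection onto that part is a sum of terms $pp^*$, where

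$$p:x_e\to a_i\otimes y_e\otimes\bar a_j$$

runs through isometries with orthogonal ranges.

Bending legs preserves $\operatorname{Tr}(p^*p)=d_{x_e}$. After bending, $p$ and $p^*$ have the form in Lemma 3. So there are at most $C$ such isometries, and the bent morphisms have operator norm at most $Cd_{a_i}^{-1/2}$. The arcs connect all boundary circles, so Lemma 3 also gives the last assertion of the proposition.

The inner product is now a sum of at most $C$ spherical diagrams, each multiplied by $\prod_e d_{x_e}^{-1}$. In each diagram the strands $a_i$ join into a single circle, parallel to the boundary of the disc. This circle passes through the $n$ coupons $f_i$ and through $2(1-\chi)$ coupons of the form $p$ or $p^*$. Each of these coupons has one further leg going inward to $y$, and one going outward to $x^*$.

Cut this circle at one point. The diagram becomes the trace of a composite

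$$a_1\xrightarrow{\,y\otimes1\,}Y_1\otimes\cdots\otimes Y_s\otimes a_1\to\cdots\to a_1\otimes X_1\otimes\cdots\otimes X_s\xrightarrow{\,1\otimes x^*\,}a_1 .$$

Each middle arrow is one coupon tensored with identities. By Lemma 3, each $f_i$ has operator norm at most $C$. The composite therefore has norm at most $Cd_{a_1}^{\chi-1}$. Its trace contributes one more factor $d_{a_1}$. $\square$

The exponent is sharp: for empty nets and compatibly oriented loops $L_a$, the coefficient equals $d_a^{\chi}$.

**Lemma 5.** If $f\in\mathcal B(X,Y)$ has degree $a$, then $\|f\|_r\le C\dim a$.

*Proof.* Fix $\xi,\eta\in\mathcal O_\mu$. For unit vectors $\alpha,\beta\in\mathbb C^{\dim a}$, put $A_k=\sum_i\bar\alpha_iu_{ik}$ and $B_k=\sum_j\bar\beta_ju_{jk}$. By (4),

$$\sum_{i,j}\bar\alpha_i\beta_j\langle\eta,u_{ij}\cdot\xi\rangle=\sum_kt^{\epsilon_k}q^{(2\rho,\epsilon_k)}\langle A_k^*\eta,\xi B_k^*\rangle .$$

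By (2), $\|A_k^*\|_2^2=\|B_k^*\|_2^2=q^{-(2\rho,\epsilon_k)}/d_a$. Multiplication by $\xi$ and by $\eta$ is bounded, so each summand is at most $C/d_a$ in modulus.

It follows that $\|(w^*\otimes1)c_a(1\otimes v)\|\le C\dim a/d_a$ for fixed $v,w$, uniformly in $t$. By (5) and Lemma 3, $|\langle w,vf\rangle|\le C\dim a$. This proves the lemma, since $\pi_{\mu,t}(X)$ and $\pi_{\mu,t}(Y)$ are finite-dimensional and vanish for all but finitely many $\mu$. $\square$

## 5. Proof of Theorem A

We treat connected surfaces and use tensor products otherwise.

### Surfaces with boundary

Let $\chi(\Sigma)<0$ and $n\ge1$. We write the formulas for left actions. At a circle with a right action, use the opposite category and the conjugate module $\bar\pi$, on which $f\bar v=\overline{vf^*}$.

For nets $x,y$, define

$$[y,x]=\sum_{\mathbf f}\langle x,\mathbf fy\rangle_\Sigma\,\mathbf f^*,$$

where $\mathbf f$ runs over tensor products of basis elements. By Proposition 4, Lemma 5 and (1), this series converges absolutely in $\mathcal T_r^{\otimes n}$. Its sum is characterized by

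$$\tau(\mathbf g[y,x])=\langle x,\mathbf gy\rangle\qquad(\mathbf g\in\mathcal T^{\otimes n}).$$

Consequently $[\mathbf gy,x]=\mathbf g[y,x]$ and $[y,x]^*=[x,y]$. Moreover,

$$\sum_{i,j}\tau\big(\mathbf g_j[x_j,x_i]\mathbf g_i^*\big)=\Big\|\sum_j\mathbf g_jx_j\Big\|^2\ge0 .$$

Since $m$ has full support, $\tau$ is faithful on $\mathcal T_r^{\otimes n}$. Thus every matrix $([x_j,x_i])_{j,i}$ is positive.

For **every** choice of labels, the formula

$$(v\otimes x,w\otimes y)=\langle v,w[y,x]\rangle=\sum_{\mathbf f}\langle v,w\mathbf f^*\rangle\langle x,\mathbf fy\rangle_\Sigma\tag{7}$$

therefore defines a positive semidefinite form on the algebraic tensor product $\boldsymbol\pi\otimes_{\mathcal T^{\otimes n}}S(\Sigma)$. We define $\mathcal H(\Sigma;\boldsymbol\pi)$ to be its Hausdorff completion.

The form (7) is real-analytic in the parameters $t_i$. Indeed, a coefficient $\langle v,wf^*\rangle$ with $f$ of degree $a$ is a trigonometric polynomial with at most $\dim a$ terms. By Lemma 5 its Fourier coefficients are $O(\dim a)$, and its frequencies have length $O(\log d_a)$. By (1) and (6), the series converges uniformly on a complex neighbourhood of $T^n$.

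### Closed surfaces

Let $\Sigma$ be closed of genus at least two. Let $\Gamma$ be any nonempty family of disjoint simple closed curves, possibly contractible, transverse to the graphs $x$ and $y$. Put

$$B_\Gamma(x,y)=\sum_{\mathbf f}\langle x,\mathbf fy\mathbf f^*\rangle_{\Sigma_\Gamma}.$$

Apply Proposition 4 to each component of $\Sigma_\Gamma$. Since $\Sigma$ is connected, one degree $a$ determines all the others up to boundedly many choices. Euler characteristics add, so the series is dominated by $C\sum_ad_a^{\chi(\Sigma)}<\infty$.

By absolute convergence and Lemma 1, adding a curve to $\Gamma$ does not change $B_\Gamma$. Given $\Gamma$ and $\Gamma'$, choose a circle $\delta$ bounding a small disc $D$ disjoint from $\Gamma,\Gamma',x,y$. Then

$$B_\Gamma=B_{\Gamma\cup\delta}=B_\delta=B_{\Gamma'\cup\delta}=B_{\Gamma'}.$$

Call the common value $(x,y)$. Computing with $\delta$ gives

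$$(x,y)=\sum_ad_a\langle x,L_ay\rangle_{\Sigma\setminus D}.\tag{8}$$

This form respects each local relation, because $D$ can be chosen outside the disc supporting that relation. It therefore descends to a diffeomorphism invariant form on $S(\Sigma)$. The next computation shows that it is positive semidefinite. We define $\mathcal H(\Sigma)$ to be its Hausdorff completion.

### Factorization

Let $\Gamma$ be as in part 2 of the theorem. By Lemma 1 if $\Sigma$ has boundary, and by definition if it is closed,

$$(v\otimes x,w\otimes y)=\sum_{\mathbf g,\mathbf f}\langle v,w\mathbf g^*\rangle\langle x,\mathbf g\,\mathbf fy\mathbf f^*\rangle_{\Sigma_\Gamma}.\tag{9}$$

Here $\mathbf g$ acts at $\partial\Sigma$ and $\mathbf f$ acts at $\Gamma$. In the closed case, omit $v,w,\mathbf g$.

For a graph $x$ with value $X$ on $\Gamma$, set

$$\Phi_\Gamma(v\otimes x)(\boldsymbol\sigma)=\sum_e v\otimes e\otimes\bar e\otimes x,\tag{10}$$

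where $e$ runs over an orthonormal basis of $\boldsymbol\sigma(X)$. By (7), the inner product of two such vectors at $\boldsymbol\sigma$ is

$$\sum_{\mathbf g,\mathbf f,\mathbf f'}\langle v,w\mathbf g^*\rangle\,\big\langle\boldsymbol\sigma(\mathbf f'^*),\boldsymbol\sigma(\mathbf f^*)\big\rangle_{HS}\,\langle x,\mathbf g\,\mathbf fy\mathbf f'^*\rangle_{\Sigma_\Gamma}.$$

Every component of $\Sigma_\Gamma$ has $\chi<0$, so this series converges absolutely and uniformly. It is supported on finitely many components of $\Lambda^k$. We may therefore integrate term by term. By (P2) the middle factor integrates to $\delta_{\mathbf f,\mathbf f'}$, and the result is (9).

For a closed surface, taking $\Gamma$ to be one nonseparating curve proves that (8) is positive semidefinite. In all cases, (10) defines an isometry.

To prove surjectivity, take any net $x$ on $\Sigma_\Gamma$, with values $Y$ and $X$ on the two sides of $\Gamma$. For $g\in\mathcal T^{\otimes k}(X,Y)$, the net $gx$ can be glued along $\Gamma$. Its image is $\sum_ev\otimes eg\otimes\bar e\otimes x$. These sections span a dense subspace by Lemma 2.

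Formula (10) is compatible with diffeomorphisms and with cutting in stages. This proves part 2. Part 1 follows because the construction involves no choices, and reflection combined with adjoints of coupons conjugates all the inner products.

### The pair of pants

Cut $\Sigma_{0,3}$ along two arcs into a disc and annuli around the first two circles. This gives

$$(\pi_1,\pi_2)\otimes_{\mathcal T^{\otimes2}}S(\Sigma_{0,3})=\bigoplus_{a,b}\pi_1(a)\otimes\pi_2(b)\otimes\mathcal C(-,a\otimes b).$$

The map $v\otimes w\otimes\phi\mapsto(v\otimes w)\phi$ identifies this space with the algebraic tensor product $E$ of the two representations. A strand parallel to the third circle can be slid into the two annuli. By (5), it then acts through the composite of the two half-braidings. So the identification respects the action of $\mathcal T$.

Summing (7) over the first two circles only gives the form

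$$d_a^{-1}d_b^{-1}\langle v,v'\rangle\langle w,w'\rangle\operatorname{Tr}(\phi^*\phi'),$$

which is the inner product of $E$. Thus $\mathcal H(\Sigma_{0,3};\pi_1,\pi_2,\bar\sigma)$ is the Hausdorff completion of $E\otimes_{\mathcal T}\bar\sigma$ for

$$(x\otimes\bar e,y\otimes\bar e')=\sum_f\langle x,yf^*\rangle\,\overline{\langle e,e'f^*\rangle}.$$

For $x\in E(X)$, consider the section $\sigma\mapsto\sum_e(x\otimes\bar e)\otimes e$. This assignment intertwines $\mathcal T$. By (P2), the squared norm of the section is $\sum_f\langle x,xf^*\rangle\tau(f)=\|x\|^2$. The range is dense by Lemma 2. This proves part 3. $\square$

## 6. Proof of Theorem B

Write $\pi_i=\pi_{\mu_i,t_i}$. By Theorem A, we must compute

$$M(\mu,t)=\dim\mathcal H(\Sigma_{0,3};\pi_1,\pi_2,\bar\pi_{\mu,t})$$

for almost every $t$. It vanishes unless $\mu\in\mu_1+\mu_2+Q$, since otherwise $\pi_1\otimes\pi_2$ and $\pi_{\mu,t}$ have no common $K_q$-type. Fix $\mu$ in this coset.

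The number $M(\mu,t)$ is the supremum of the ranks of countably many Gram matrices, each real-analytic on the connected manifold $T$. It is therefore constant almost everywhere. So it suffices to prove a lower bound on some open subset of $T$.

Let $r$ be the rank and $N$ the number of positive roots.

### Step 1. A model for the tensor product

Let $H$ be the space of $\pi_1$, with weight spaces $H_\nu$. The map $v\otimes\eta\mapsto v_{(-1)}\eta\otimes v_{(0)}$ is a unitary from $\pi_1\otimes\pi_2$ onto the completion of $\bigoplus_\nu\mathcal O_{\nu+\mu_2}\otimes H_\nu$. In this model $K_q$ acts on the first factor only. By (3), (4) and unitarity of $(u_{ij})$,

$$u_{ij}(\eta\otimes v)=\sum_{k,l}t_2^{\epsilon_l}q^{(2\rho,\epsilon_l)}\,u_{ik}\eta u_{jl}^*\otimes\pi_1(u_{kl})v.\tag{11}$$

This is the quantum form of Mackey's tensor identity.

### Step 2. Asymptotic translations

We use Soibelman's representations and the Reshetikhin–Yakimov formula for the Haar state [RY, §§3–5].

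Choose a reduced word $w_0=s_{i_1}\cdots s_{i_N}$ for the longest element of $W$. Let $\varpi_i$ be the basic representation of the $i$-th quantum $SU(2)$ on $\ell^2(\mathbb N)$, regarded as a representation of $\mathcal O$. Regard $s\in T$ as a character of $\mathcal O$. The representations

$$\varpi_s=\varpi_{i_1}\otimes\cdots\otimes\varpi_{i_N}\otimes s$$

of the type I algebra $C(K_q)$ are irreducible and pairwise inequivalent. Moreover,

$$h(f)=\int_T\operatorname{tr}(\varpi_s(f)D)\,ds,$$

where $D$ is a positive, injective, diagonal trace class operator on $\ell^2(\mathbb N^N)$.

Hence $f\mapsto(\varpi_s(f)D^{1/2})_s$ identifies $L^2(\mathcal O,h)$ with $L^2(T)\otimes HS(\ell^2(\mathbb N^N))$. It identifies $H$ with $s^{\mu_1}\otimes HS$. Write $\varpi$ for $\varpi_s$ at the identity of $T$. By (2),

$$\varpi(u_{jk})^*D^{1/2}=q^{-(\rho,\epsilon_j+\epsilon_k)}D^{1/2}\varpi(u_{jk})^*.$$

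So on Hilbert–Schmidt operators $Z$, formula (4) becomes

$$\pi_1(u_{ij})Z=\sum_kt_1^{\epsilon_k}q^{(\rho,\epsilon_k-\epsilon_j)}\varpi(u_{ik})\,Z\,\varpi(u_{jk})^*.\tag{12}$$

In each $\varpi_i$, the two off-diagonal generators have size $O(q^n)$ on the $n$-th basis vector. The two diagonal generators act as opposite unit shifts, up to $O(q^n)$. Therefore

$$\varpi(u_{kl})|\mathbf n\rangle=\delta_{kl}|\mathbf n+\iota\epsilon_k\rangle+O(q^{\min\mathbf n}),\qquad\iota\lambda=\pm\big((\lambda,\alpha_{i_j}^\vee)\big)_{j=1}^N,$$

with one overall sign. The map $\iota:P\to\mathbb Z^N$ is injective. The open cone $\mathcal D\subset P\otimes\mathbb R$ on which all coordinates of $\iota$ are positive is nonempty.

The rank one formulas also show that $s\otimes\varpi_i$ and $\varpi_i\otimes s_i(s)$ are conjugate by a diagonal unitary $|n\rangle\mapsto z^n|n\rangle$. Iterating along the reduced word shows that $|\mathbf n'\rangle\langle\mathbf n|\in H$ is a weight vector whose weight depends only on $\mathbf n'-\mathbf n$.

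Every weight in $\mu_1+Q$ occurs in $H$. We can thus fix $\mathbf k\in\mathbb Z^N$ such that the orthonormal vectors

$$Z_{\mathbf n}=|\mathbf n+\mathbf k\rangle\langle\mathbf n|\qquad(\mathbf n,\ \mathbf n+\mathbf k\in\mathbb N^N)$$

all have weight $\mu-\mu_2$. Put $Z_{\mathbf n}=0$ for the remaining $\mathbf n\in\mathbb Z^N$. By (12),

$$\pi_1(u_{kl})Z_{\mathbf n}=\delta_{kl}\,t_1^{\epsilon_k}Z_{\mathbf n+\iota\epsilon_k}+O(q^{\min\mathbf n}).\tag{13}$$

### Step 3. Comparison with multiplication operators

Let $X$ be the simple object with extremal weight $\mu$. Then $\pi_{\mu,t}(X)$ is a line, spanned by a unit vector $\xi$. Each $g\in\mathcal T(X,X)$ acts on it by a trigonometric polynomial $g(t)$. Write $R(g)$ for the action of $g$ on $(\pi_1\otimes\pi_2)(X)$.

Let $I$ be a set of representatives for $\mathbb Z^N/\iota P$. Identify $\ell^2(\mathbb Z^N)$ with $L^2(T)\otimes\ell^2(I)$ by

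$$\delta_{\mathbf n+\iota\lambda}\longleftrightarrow(t/t_1t_2)^\lambda\otimes\delta_{\mathbf n}\qquad(\mathbf n\in I,\ \lambda\in P).$$

Define a partial isometry $J:\ell^2(\mathbb Z^N)\to(\pi_1\otimes\pi_2)(X)$ by $J\delta_{\mathbf n}=\xi\otimes Z_{\mathbf n}$.

Substitute (13) into (11). Up to the error term, the result is formula (4), with $t^\lambda$ replaced by $(t_1t_2)^\lambda$ times translation by $\iota\lambda$. By (5), $g$ acts through a fixed finite linear expression in the $u_{ij}$. Hence

$$\|(R(g)J-Jg)\delta_{\mathbf n}\|\le C_g\min(1,q^{\min\mathbf n}),\tag{14}$$

where $g$ acts on $L^2(T)$ by multiplication by $g(t)$.

### Step 4. The wave operator

By (P1), the real functions $g(t)$, for $g=g^*$, separate points of $T$ up to finite ambiguity. By the constant rank theorem, their differentials span the cotangent space at some point.

We can therefore choose a self-adjoint $\omega\in\mathcal T(X,X)$ and a nonempty open set $U\subset T$ on which $\nabla\omega\in\mathcal D$. Shrink $U$ so that $t\mapsto\pi_{\mu,t}$ is injective on it.

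Let $\varphi\in C_c^\infty(U)\otimes\mathbb C[I]$. Choose a compact neighbourhood $\mathcal D_0\subset\mathcal D$ of the values of $\nabla\omega$ on the support of $\varphi$. For real $s\to+\infty$, integration by parts shows that the Fourier coefficients of $e^{is\omega}\varphi$ at $\lambda\notin s\mathcal D_0$ are $O((s+|\lambda|)^{-j})$ for every $j$.

The remaining $O(s^r)$ coefficients are bounded. For large $s$ they lie at points with $\min\mathbf n\ge cs$, where $c>0$. Thus (14) gives

$$\|(R(g)J-Jg)e^{is\omega}\varphi\|=O(s^{-2}),\qquad\|Je^{is\omega}\varphi\|\to\|\varphi\|.\tag{15}$$

We now apply Cook's method. Taking $g=\omega$ in (15) shows that $e^{-isR(\omega)}Je^{is\omega}\varphi$ has an integrable derivative. So

$$\Omega\varphi=\lim_{s\to+\infty}e^{-isR(\omega)}Je^{is\omega}\varphi$$

exists and extends to an isometry on $L^2(U)\otimes\ell^2(I)$.

We claim that $\Omega$ intertwines all of $\mathcal T(X,X)$. By Theorem A(3), $R$ extends to $\mathcal T_r(X,X)$. By density, the first expression in (15) tends to zero for every $g\in\mathcal T_r(X,X)$.

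Let $p$ be the central projection of the component $\mu$, given by (P3). Taking $g=1-p$ shows that $R(p)\Omega=\Omega$. The algebra $p\mathcal T_r(X,X)$ is commutative, because the spaces $\pi_{\mu,t}(X)$ are lines. Hence $R(gp)$ commutes with $R(\omega)$, and

$$R(g)\Omega=R(gp)\Omega=\Omega g.$$

This proves the claim. It follows that $M(\mu,t)\ge|I|$ almost everywhere on $U$, and hence almost everywhere on $T$.

If $G\ne SL_2$, then $N>r$, so $I$ is infinite and the proof is complete. For $SL_2$ we obtain $M\ge1$.

### Step 5. The upper bound for $SL_2$

This bound is due to [BR]. We give a proof in the form needed in Section 7.

Let $V$ be the fundamental representation, and identify $P$ with $\mathbb Z$. By the Temperley–Lieb description of $\mathcal C$, string net spaces are spanned by crossingless diagrams of $V$-coloured arcs and curves. Each diagram defines a vector up to a nonzero scalar.

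For $n\ge0$, the space $\pi_{n,t}(V^{\otimes k})$ is zero if $k<n$ and is a line if $k=n$. By irreducibility, this line generates the module.

So the space of a pair of pants with labels $\pi_{n_i,t_i}$ is spanned by diagrams with $n_i$ endpoints on the $i$-th circle, tensored with these lines. A diagram with a boundary-parallel arc gives zero. All other diagrams arise from one *standard diagram* by rotating boundary circles and adding trivial or boundary-parallel loops. These operations act by scalars. Thus the standard diagram spans the space, and $M\le1$. $\square$

## 7. Proof of Theorem C

**Part 1.** The braiding identifies nets on $\Sigma$ with ribbon graphs in $\Sigma\times[0,1]$, modulo skein relations. Write $xy$ for $y$ stacked above $x$. The nets without boundary points form the algebra $A(\Sigma)$.

Define $x^\dagger$ by reversing the arrows and the coorientation of the ribbon graph, and replacing coupons by their adjoints. For real $q$, the braiding of $\mathcal C$ satisfies $c_{a,b}^*=c_{b,a}$, so this operation respects the skein relations. It is antilinear, involutive and compatible with stacking.

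Suppose $\Sigma$ has boundary. The functional $\mathrm{YM}_0=\langle\emptyset,\cdot\rangle$ is computed by projecting onto invariants across the discs $e\times[0,1]$, for arcs $e$ cutting $\Sigma$ into discs, and evaluating in the remaining balls.

Apply this to $x^\dagger y$, joining any boundary points of $x$ and $y$ along $\partial\Sigma\times[0,1]$. Each arc forces equal colours and contributes $d_{a_e}^{-1}$. Each ball contributes the disc inner product. Hence

$$\mathrm{YM}_0(x^\dagger y)=\langle x,y\rangle_\Sigma.$$

It follows that $\langle x,zy\rangle=\langle xz^\dagger,y\rangle$ for $z\in A(\Sigma)$. Stacking commutes with the collar actions, so the same identity holds for the forms (7) and (8). Both actions therefore preserve null vectors and descend to the dense subspace spanned by nets.

A loop along a component of $\Gamma$, passing over all strands or under all strands, is central in $\mathcal T$. It acts by a scalar in each irreducible module, so (10) diagonalizes it.

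**Part 2.** If $n\ge1$, take the labels $\pi_{0,t_i}$, and let $\mathbf 1$ be the empty net tensored with the unit $K_q$-invariant vectors. By (2), (4) and (5), $L_a$ acts on the $i$-th such vector by $\chi_a(t_i)$. If $\Sigma$ is closed, let $\mathbf 1$ be the empty net.

In both cases, (7) and (8) give $\mathrm{YM}(z)=(\mathbf 1,z\mathbf 1)$, with absolute convergence. Since $z\mathbf 1=\mathbf 1z$, part 1 gives

$$\mathrm{YM}(z^\dagger z)=\|z\mathbf 1\|^2\ge0,$$

and

$$\mathrm{YM}(xy)=(\mathbf 1,x\mathbf 1y)=(y^\dagger\mathbf 1,x\mathbf 1)=\mathrm{YM}(yx).$$

For $n\ge1$, the function $\mathbf t\mapsto\mathrm{YM}(z^\dagger z)$ is real-analytic. Its integral against Weyl measure is $\langle z,z\rangle_\Sigma$, which is positive for $z\ne0$. The function is therefore positive almost everywhere.

**Part 3.** Multicurves without contractible components span $A(\Sigma)$. We show that their images in $\mathcal H(\Sigma)$ are linearly independent.

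Choose a pants decomposition $\Gamma=(\gamma_j)$ whose dual graph is a cycle of length $2g-2$ with alternate edges doubled, where $g$ is the genus. Orient the edges around the cycle. Each pair of pants then has three distinct boundary curves, and has the type considered in Theorem B or its mirror image.

Let $z$ be a nontrivial linear combination of multicurves. Among those that occur, choose one whose intersection numbers $n_j$ with the $\gamma_j$ have maximal sum. Evaluate $\Phi_\Gamma(z)$ at $\sigma_j=\pi_{n_j,t_j}$.

Any multicurve in $z$ with different intersection numbers meets some $\gamma_j$ fewer than $n_j$ times. It contributes zero to (10).

Let $x_0$ be a multicurve obtained by gluing the standard diagrams of Step 5. By the Dehn–Thurston classification [PH], each remaining multicurve is obtained from $x_0$ by inserting at each $\gamma_j$:

- a power of the one-step rotation, if $n_j>0$;
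- a number of parallel loops, if $n_j=0$.

The one-step rotation is a unitary of degree $V$. It acts on the line $\pi_{n_j,t_j}(V^{\otimes n_j})$ by a function $\alpha t_j+\beta t_j^{-1}$ of modulus one, hence by a constant times $t_j^{\pm1}$. A parallel loop acts by $t_j+t_j^{-1}$.

Distinct multicurves therefore contribute linearly independent Laurent polynomials. On this component of $\Lambda^{3g-3}$, we obtain

$$\Phi_\Gamma(z)=F(\mathbf t)\,\Phi_\Gamma(x_0)$$

with $F$ a nonzero Laurent polynomial.

The vector $\Phi_\Gamma(x_0)$ is a tensor product of standard diagrams. Each spans its pants space by Step 5, and these spaces are nonzero for almost every $\mathbf t$ by Theorem B. Hence $\Phi_\Gamma(z)\ne0$, and $\mathrm{YM}(z^\dagger z)>0$.

Finally, a mapping class acting trivially on $\mathcal H(\Sigma)$ fixes every isotopy class of simple closed curves, by this linear independence. It commutes with all Dehn twists and is therefore central. The centre is trivial in genus at least 3 [FM]. $\square$

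## References

- **[BFK]** D. Bullock, C. Frohman, J. Kania-Bartoszyńska, *The Yang–Mills measure in the Kauffman bracket skein module*, arXiv:math/0005218.
- **[BNR]** E. Buffenoir, K. Noui, Ph. Roche, *Hamiltonian quantization of Chern–Simons theory with SL(2,C) group*, Class. Quantum Grav. 19 (2002).
- **[BR]** E. Buffenoir, Ph. Roche, *Tensor products of principal unitary representations of quantum Lorentz group and Askey–Wilson polynomials*, J. Math. Phys. 41 (2000).
- **[CM]** F. Costantino, B. Martelli, *An analytic family of representations for the mapping class group of punctured surfaces*, arXiv:1210.2666.
- **[FM]** B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton, 2012.
- **[FZ]** C. Frohman, J. K. Zhong, *The Yang–Mills measure in the SU(3) skein module*, arXiv:1706.02568.
- **[GRRY]** A. Gadde, L. Rastelli, S. Razamat, W. Yan, *The 4d superconformal index from q-deformed 2d Yang–Mills*, Phys. Rev. Lett. 106 (2011).
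- **[GT]** D. Gaiotto, J. Teschner, *Schur quantization and complex Chern–Simons theory*, arXiv:2406.09171.
- **[Han]** M. Han, *Hamiltonian quantization of complex Chern–Simons theory at level-k*, arXiv:2504.16367.
- **[Hat]** A. Hatcher, *On triangulations of surfaces*, Topology Appl. 40 (1991).
- **[Ki]** A. Kirillov Jr., *String-net model of Turaev–Viro invariants*, arXiv:1106.6033.
- **[NY]** S. Neshveyev, M. Yamashita, *A few remarks on the tube algebra of a monoidal category*, Proc. Edinb. Math. Soc. 61 (2018).
- **[PH]** R. Penner, J. Harer, *Combinatorics of Train Tracks*, Princeton, 1992.
- **[PSV]** S. Popa, D. Shlyakhtenko, S. Vaes, *Cohomology and L²-Betti numbers for subfactors and quasi-regular inclusions*, Int. Math. Res. Not. (2018).
- **[RY]** N. Reshetikhin, M. Yakimov, *Quantum invariant measures*, arXiv:math/0101048.
- **[SV]** Y. Sakellaridis, A. Venkatesh, *Periods and Harmonic Analysis on Spherical Varieties*, Astérisque 396 (2017).
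- **[VY]** C. Voigt, R. Yuncken, *The Plancherel formula for complex semisimple quantum groups*, Ann. Sci. Éc. Norm. Supér. 56 (2023), arXiv:1906.02672.
- **[W]** E. Witten, *Quantization of Chern–Simons gauge theory with complex gauge group*, Comm. Math. Phys. 137 (1991).
- **[Wa]** K. Walker, *TQFTs*, notes, 2006.
- **[Wi]** F. L. Williams, *Tensor Products of Principal Series Representations*, Lecture Notes in Math. 358, Springer, 1973.
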